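# The zero-noise limit at a generic homogeneous singularity: escape, Poisson cascades and freezing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the small-noise behaviour of $dX=b(X)\,dt+\varepsilon\,dW$, $X(0)=0$, for drifts on $\mathbb R^d$ that are homogeneous of degree $\alpha\in[0,1)$ and have Morse–Smale angular dynamics, under two nondegeneracy conditions. In dimensions two and three this covers an open and dense set of homogeneous drifts. One explicit exponent $\kappa$ decides the outcome. If $\kappa=0$, the noise selects rays or spirals that leave the origin for good. If $0<\kappa<1-\alpha$, it selects a Poisson concatenation of loops, which returns to the origin on a set of times of Hausdorff dimension $\kappa/(1-\alpha)$. If $\kappa\ge1-\alpha$, it selects the zero solution, even when other solutions leave the origin instantly and go to infinity.

## 1. Introduction and results

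### 1.1 Background

Let $X^\varepsilon$ solve
$$dX^\varepsilon=b(X^\varepsilon)\,dt+\varepsilon\,dW,\qquad X^\varepsilon(0)=0, \tag{1}$$
and suppose that $\dot x=b(x)$, $x(0)=0$, has many solutions. Which of them survive as $\varepsilon\to0$?

In dimension one, Bafico and Baldi [1] showed that the noise selects extremal solutions. They suggested that it prefers the solutions that leave the origin fastest. Fjordholm, Musch and Pilipenko [2] extended the theory to $L^\infty$ drifts, and noted that the explicit formulas behind it offer little hope in higher dimensions.

For $d\ge2$, limit points are Filippov solutions [3], and for general Hölder drifts there may be no limit [4]. Singularities along a hyperplane are treated in [5]. For an isolated singular point, the best results I know are the following.

* Pilipenko and Proske [6] identify the limit when the drift is asymptotically radial and points outward.
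* Delarue and Maurelli [7] treat gradients of potentials modelled on $|x|^{1+\alpha}\Theta(x/|x|)$ with $\Theta\ge0$. They prove instant escape and concentration of the direction near local maxima of $\Theta$.
* Li and Zhang [8] prove instant escape for strictly outward drifts under an Osgood-type condition, and angular selection for a class with gradient structure.
* Drivas, Mailybaev and Raibekas [9, 10] study non-gradient homogeneous fields through the attractors of the angular dynamics. They modify the field in a small ball instead of adding Brownian noise, and assume that the modification sends solutions toward an outgoing attractor.

Here we assume neither a gradient structure nor a sign for the radial component.

### 1.2 Setting

Let $d\ge2$, and let $W$ be a Brownian motion with any nondegenerate covariance. Fix $\alpha\in[0,1)$, and put $\beta=1-\alpha$ and $\gamma=(1+\alpha)/2$. Let
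$$b(x)=|x|^\alpha\big(f(\theta)\,\theta+G(\theta)\big),\qquad \theta=x/|x|,\qquad b(0)=0,$$
where $f$ is a smooth function and $G$ is a smooth tangent field on $\mathbb S^{d-1}$. Every $\alpha$-homogeneous field that is smooth off the origin has this form. The case $\alpha=0$ gives bounded discontinuous drifts.

For a path $x$ put $(S_\ell x)(t)=\ell\,x(t/\ell^\beta)$. Let $Y$ solve (1) with $\varepsilon=1$. As in [6],
$$X^\varepsilon\overset{\rm law}=S_\ell Y,\qquad \ell=\varepsilon^{1/\gamma}. \tag{2}$$

Identify $\mathbb R^d\setminus\{0\}$ with the cylinder $M=\mathbb R\times\mathbb S^{d-1}$ by $x=e^\rho\theta$. We call $\rho$ the *level*, and we use the product metric and volume on $M$. After the time change $dt=e^{\beta\rho}ds$, the ODE becomes
$$\rho'=f(\theta),\qquad\theta'=G(\theta).$$
Its flow $\varphi_s$ commutes with the shifts $\sigma_a(\rho,\theta)=(\rho+a,\theta)$.

**(H1)** *$G$ is Morse–Smale.* That is, its nonwandering set consists of finitely many hyperbolic equilibria and periodic orbits $\Gamma_i$, whose stable and unstable manifolds meet transversally.

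For each such *critical element* $\Gamma_i$, let:

* $P_i$ be its period, with $P_i=0$ for an equilibrium;
* $f_i$ be the time average of $f$ on it;
* $k_i$ be the number of its positive Lyapunov exponents, and $\lambda_i$ their sum, both with multiplicity.

Thus $\lambda_i=0$ exactly for sinks. Call $\Gamma_i$ *outgoing* if $f_i>0$, and define
$$\boxed{\ \kappa=\min\{\lambda_i/f_i:\ f_i>0\}\ }\qquad(\min\emptyset=\infty).$$

**(H2)** *$f_i\ne0$ for every $i$.*

**(H3)** *If $0<\kappa<\infty$, the minimum is attained at only one element, denoted $\Gamma_*$.*

These conditions are open in $(f,G)$. For $d=2,3$ they are also dense: (H1) is dense by Peixoto's theorem [11], and (H2) and (H3) then follow by perturbing $f$.

**Solutions leaving the origin.** Let $\Gamma_i$ be outgoing and let $p\in\hat\Gamma_i:=\mathbb R\times\Gamma_i$. The strong unstable leaf
$$W^{uu}(p)=\{x:\operatorname{dist}(\varphi_{-s}x,\varphi_{-s}p)\to0\text{ as }s\to\infty\}$$
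is a smooth $k_i$-dimensional manifold. For $x\in W^{uu}(p)$, the solution of $\dot x=b(x)$ through $x$ emerges from the origin in finite time. Let $e_x$ be this solution, started from the origin at time $0$ and stopped at its return time $\zeta\le\infty$. If $\zeta<\infty$, we call it a *loop*.

Let $J_s(x)$ be the Jacobian of $\varphi_s$ along the leaf. Let $\mathfrak m_p$ be the measure on $W^{uu}(p)$ with the usual unstable density $\lim_{s\to\infty}J_{-s}(x)/J_{-s}(p)$. Let $\mathbf n_p$ be its image under $x\mapsto e_x$. When $\Gamma_*$ exists, fix $p_*\in\hat\Gamma_*$ and put $\mathbf n_*=\mathbf n_{p_*}$.

**Cascades.** Let $\mathbf n$ be an infinite measure on loops with $\int(\zeta\wedge1)\,d\mathbf n<\infty$. Take a Poisson process $(s_j,e_j)$ of intensity $ds\otimes\mathbf n$, $s>0$. Run the loops $e_j$ one after another in the order of the $s_j$, with no waiting. We call the resulting path the *cascade* with loop measure $\mathbf n$. Its law is unchanged if $\mathbf n$ is multiplied by a constant.

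### 1.3 Results

**Theorem 1.** *Assume (H1)–(H3). There is a random solution $X$ of $X(t)=\int_0^tb(X(s))\,ds$ such that the Prokhorov distance on $C([0,\infty);\mathbb R^d)$ between the laws of $X^\varepsilon$ and $S_{\varepsilon^{1/\gamma}}X$ tends to $0$ as $\varepsilon\to0$. It has the following form.*

**I. Escape, $\kappa=0$.** *$X=e_p$, where $p$ is a random point in the union of the $\hat\Gamma_i$ over the outgoing sinks. Every outgoing sink has positive probability.*

**II. Cascade, $0<\kappa<\beta$.** *$X$ is the cascade with loop measure $\int S_{e^a}\mathbf n_*\,\nu(da)$, for some probability measure $\nu$ on $[0,f_*P_*]$. Almost surely, its zero set accumulates at $t=0$ and has Hausdorff dimension $\kappa/\beta$.*

**III. Freezing, $\kappa\ge\beta$.** *$X\equiv0$.*

*In case III, and whenever the outgoing sinks (case I) or $\Gamma_*$ (case II) are equilibria, $X$ is self-similar and $X^\varepsilon\Rightarrow X$. In case II with $\Gamma_*$ an equilibrium, the loop measure is exactly $\mathbf n_*$, so the limit does not depend on the covariance of $W$.*

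To my knowledge, the cascade and the transition at $\kappa=1-\alpha$ are new. Neither can occur for outward or gradient drifts. They show that noise need not prefer the solutions that leave fastest.

**Example.** Let $\mathbf e$ be a unit vector, let $\mu\ne0$, and let
$$b(x)=|x|^\alpha\big[(1+\mu)(\theta\cdot\mathbf e)\,\theta-\mu\,\mathbf e\big].$$
If $\phi$ is the angle between $\theta$ and $\mathbf e$, then $f=\cos\phi$ and $G=\mu\sin\phi\,\partial_\phi$. The ray $(\beta t)^{1/\beta}\mathbf e$ is the fastest solution for every $\mu$, but it is selected only when $\mu<0$.

For $\mu>0$ we have $\kappa=(d-1)\mu$. If $\kappa\ge\beta$, the limit is $0$. If $\kappa<\beta$, the limit is a cascade of the loops $|x|=a(\sin\phi)^{1/\mu}$. Each loop lies in a uniformly distributed half-plane bounded by $\mathbb R\mathbf e$, and the sizes have intensity $a^{-\kappa-1}da$. Indeed, the stereographic coordinate $\xi\in\mathbb R^{d-1}$, with $|\xi|=2\tan(\phi/2)$, linearizes $G$. So $\mathfrak m_{p_*}$ is a multiple of $d\xi$, and $a$ is proportional to $|\xi|^{-1/\mu}$.

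Case I does not need transversality. This gives a full limit theorem for Morse potentials of either sign.

**Corollary 2.** *Let $b=\nabla(|x|^{1+\alpha}\Theta(\theta))$, where $\Theta$ is a Morse function, $0$ is not a critical value, and $\max\Theta>0$. Then $X^\varepsilon$ converges in law to a mixture of the rays $\big((1-\alpha^2)\Theta(\theta_i)t\big)^{1/\beta}\theta_i$. Here $\theta_i$ runs over all local maxima with $\Theta(\theta_i)>0$, and every weight is positive.*

The factor $S_{\varepsilon^{1/\gamma}}$ cannot be dropped when periodic orbits are selected.

**Proposition 3.** *Let $d=2$, $f\equiv1$ and $G=(1+\mu-\cos\theta)\,\partial_\theta$, where $\theta$ is the polar angle. For all small $\mu>0$, $X^\varepsilon$ does not converge in law.*

The weights in case I, and $\nu$ in the periodic case, are not given in closed form. Non-homogeneous corrections to $b$ and chaotic angular dynamics are not treated.

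**Method.** We cut $Y$ into *runs*, during which it follows random diffeomorphisms that are $C^1$-close to a deterministic map. A volume estimate in the spirit of Bowen and Ruelle [12] shows that a run reaches radius $R$ with probability $O(R^{-\kappa})$. A local limit theorem identifies the runs that do so. Such a run lasts a time of order $R^\beta$, which explains the threshold. Related heavy tails, caused by long stays near an unstable set, appear in [13, 14].

Below, $C$ and $c_0$ denote positive constants that may change from line to line, and $\|\cdot\|$ denotes the supremum norm of a path.

## 2. Deterministic estimates

Put $h=2P_*$ if $\Gamma_*$ exists and is periodic, and $h=1$ otherwise. Let $T=\varphi_h$.

Call a sequence of $C^1$ maps $T_l:M\to M$, $l\ge0$, *admissible* if, at every $x$, the values and first derivatives of $T_l$ and $T$ differ by at most $\eta e^{-\gamma|\rho(x)|/4}$. Here $\eta$ is a small constant, so these maps are diffeomorphisms. An *orbit* is a sequence $x_{l+1}=T_lx_l$, and $\rho_l$ denotes its levels. All constants in this section are uniform over admissible sequences.

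### 2.1 Near a critical element

Fix $\Gamma_i$. The stable manifold theorem and Floquet's theorem give smooth coordinates $(z,u)=(c,v,u)$ near $\hat\Gamma_i$, with $u\in\mathbb R^{k_i}$, that have the following properties.

* For an equilibrium, $c=c^1\in\mathbb R$ and we put $\omega=f_i$. For a periodic orbit, $c=(c^1,c^2)\in\mathbb R^2$ and we put $\omega=(f_i,1)$.
* The shift $\sigma_a$ adds $a$ to $c^1$, and $\rho-c^1$ is bounded.
* $\hat\Gamma_i=\{u=v=0\}$, and the flow on it is $c\mapsto c+s\omega$.
* The local strong unstable and strong stable leaves of $(c,0,0)$ are $\{(c,0,u)\}$ and $\{(c,v,0)\}$.
* Along $\hat\Gamma_i$, $DT$ is a constant matrix $\operatorname{diag}(I,B,A)$, with $\|B\|<1$, $\|A^{-1}\|<1$ and $|\det A|=e^{h\lambda_i}$.

For a periodic orbit, the coordinates live on the universal cover of a tubular neighbourhood, to which we lift maps and orbits. The deck transformation adds $P_i$ to $c^2$ and acts on $u$ and $v$ by orthogonal involutions.

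Let $U_i=\{|u|\le\delta,\ |v|\le\delta\}$. We first choose $\delta$ small, and then $\eta$ much smaller. In particular, the $U_i$ are disjoint and no orbit passes between two of them in one step.

The *slope* of a set $D\subset U_i$ is the supremum of $|\Delta z|/|\Delta u|$ over its chords $(\Delta z,\Delta u)$. A *$u$-set* is a compact set of slope at most $1$. We write $|D|$ for the Lebesgue measure of its projection to $\mathbb R^{k_i}$. If $k_i=0$, a nonempty $u$-set is a point and $|D|=1$.

**Lemma 4.** *Let $D_0$ be a $u$-set, possibly a single point, whose images $D_l$ lie in $U_i$ for $0\le l\le n$. Put*
$$\eta_l=\sup_{D_l}\eta e^{-\gamma|\rho|/4},\qquad E_l=\eta_l+\sup_{D_l}(|u|+|v|).$$
*There is a constant $\vartheta<1$ such that the following hold.*

*(a) Along each orbit,*
$$|v_{l+1}|\le\vartheta|v_l|+C\eta_l,\qquad |u_l|\le\vartheta|u_{l+1}|+C\eta_l,\qquad |c_{l+1}-c_l-h\omega|\le CE_l. \tag{3}$$
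*At each step, $c^1$ moves by at least $h|f_i|/2$ in the direction of the sign of $f_i$. Moreover, $\sum_lE_l\le C$.*

*(b) Each $D_l$ is a $u$-set. The slopes satisfy $\varsigma_{l+1}\le\vartheta\varsigma_l+C(\sup_{D_l}|v|+\eta_l)$, and*
$$|D_0|\le Ce^{-nh\lambda_i}|D_n|.$$

*(c) If $\mathcal G\subset U_i$ is a $C^1$ graph of slope at most $1$ over the whole ball $\{|u|\le\delta\}$, then so is $T_l\mathcal G\cap U_i$. For a sink, $T_lU_i\subset U_i$.*

*Proof.* Write $T(z,u)=(z',u')$. On $U_i$ we have $DT=\operatorname{diag}(I,B,A)+O(|u|+|v|)$, and $T$ preserves $\{u=0\}$ and $\{v=0\}$. This gives (3) and the monotonicity of $c^1$.

Since $T$ maps unstable leaves to unstable leaves, $\partial_uz'=O(|v|)$. A $u$-set has bounded diameter, so the mean value theorem gives, for its chords,
$$|\Delta u'-A\Delta u|\le CE_l|\Delta u|,\qquad |\Delta z'|\le(1+CE_l)|\Delta z|+C\big(\sup_{D_l}|v|+\eta_l\big)|\Delta u|. \tag{4}$$
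This proves the slope recursion. By induction, every $D_l$ is a $u$-set.

Monotonicity of $c^1$ gives $\sum\eta_l\le C\eta$. Taking suprema in (3) and summing gives $\sum E_l\le C$.

By (4), the map $A^{-1}u'\mapsto u$ is $(1+CE_l)$-Lipschitz. Hence $|D_l|\le(1+CE_l)^{k_i}e^{-h\lambda_i}|D_{l+1}|$, and (b) follows.

For (c), let $|\xi|\le\delta$, and let $u'(u)$ be the $u$-coordinate of the image of the point of $\mathcal G$ over $u$. By (4) and $|u'(0)|\le C\eta$, the map $u\mapsto u-A^{-1}(u'(u)-\xi)$ is a contraction of the ball. So exactly one point of $\mathcal G$ has $u'=\xi$. Its image has $|v'|\le\delta$ by (3). The inverse function theorem and (4) finish the proof. ∎

### 2.2 Itineraries

An *itinerary* on $[0,n]$ is a family of disjoint, possibly empty, integer intervals $I_i\subset[0,n]$, one for each $\Gamma_i$, that covers all but at most $N$ of the times. An orbit *follows* it if $x_l\in U_i$ for all $l\in I_i$ and all $i$. Put $n_i=\#I_i$.

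**Lemma 5.** *There is $N$ such that, for all small $\eta$, every finite orbit follows an itinerary, and*
$$\rho_n-\rho_0=h\sum_i f_in_i+O(1). \tag{5}$$
*Every orbit visits each band $\{j\le\rho\le j+1\}$ at most $C$ times. Every infinite orbit eventually stays in one $U_i$.*

*Proof.* By Meyer's theorem [15], there is a continuous function $\Psi(\theta)$ that is constant on each $\Gamma_i$ and strictly decreasing along all other trajectories of $G$. By compactness, $\Psi\circ T\le\Psi-2c_0$ outside $\bigcup U_i$.

Choose smaller shift-invariant neighbourhoods $U_i'$ of the $\hat\Gamma_i$, and open intervals $K_i$ of total length less than $c_0/4$, such that $K_i$ contains the closure of $\Psi(U_i'\cup TU_i')$. For small $\eta$:

* a step from outside $\bigcup U_i'$ decreases $\Psi$;
* a step from outside $\bigcup U_i$ decreases it by at least $c_0$;
* a step from $U_i'$ keeps it in $K_i$.

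So $\Psi$ can increase only inside $\bigcup K_i$, and $\Psi(x_n)\le\Psi(x_m)+c_0/4$ whenever $n\ge m$.

It follows that an orbit spends a bounded number of steps outside $\bigcup U_i$. Hence it makes a bounded number of sojourns in these sets. It also follows that an orbit that visits $U_i'$ and then leaves $U_i$ never returns to $U_i'$.

By (3), for small $\eta$ every sojourn in $U_i$ longer than a fixed constant meets $U_i'$. So there is at most one such sojourn, and we take it as $I_i$. The remaining statements follow from Lemma 4(a). ∎

The same band count applies to trajectories of $\varphi$. In particular, every loop satisfies $\zeta(e)\asymp\|e\|^\beta$.

### 2.3 The volume estimate

We use transversality in the following form.

**(T)** *Every strong unstable leaf of $\hat\Gamma_i$ is transverse to $\mathbb R\times W^s(\Gamma_j)$.*

Indeed, the tangent space of $\mathbb R\times W^u(\Gamma_i)$ is spanned by the leaf, $\partial_\rho$ and the flow direction. The last two are tangent to $\mathbb R\times W^s(\Gamma_j)$.

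**Lemma 6.** *For small $\eta$, the set of points in a band $\{j\le\rho\le j+1\}$ that follow a given itinerary has volume at most $C\exp(-h\sum_i\lambda_in_i)$.*

*Proof.* Suppose not. Then there is a sequence of counterexamples with $\eta\to0$, along which the ratio of the volume to the exponential tends to infinity.

Pass to a subsequence on which each $n_i$ is constant or tends to infinity. Discard the intervals of constant length, and relabel the others in time order as $I_1,\dots,I_q$. We may assume that the order, the gaps and $\min I_1$ are constant. Since bands have bounded volume, $q\ge1$.

*Claim.* Fix $i\le q$ and an integer $r\ge0$. Let $D\subset U_i$ be a $u$-set consisting of positions, at time $\min I_i+r$, of orbits that follow the itinerary. Then
$$|D|\le C\exp\Big(-h\sum_{i'\ge i}\lambda_{i'}n_{i'}\Big),$$
uniformly in $D$ and in all sufficiently late terms of the sequence.

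Given the claim, apply it with $i=1$ and $r=0$ to the slices $\{z=\text{const}\}$. Fubini's theorem and the bounded Jacobian of the first $\min I_1$ steps then contradict the choice of the sequence.

We prove the claim by downward induction on $i$. Let $D'$ be the image of $D$ at time $\max I_i$. By Lemma 4(b), it suffices to show
$$|D'|\le C\exp\Big(-h\sum_{i'>i}\lambda_{i'}n_{i'}\Big). \tag{6}$$
This is trivial for $i=q$.

Let $i<q$. It suffices to prove (6) along a subsequence of any given sequence of sets $D'$. After conjugating by shifts and deck transformations, we may assume that $D'$ converges in the Hausdorff metric to a compact set $D'_\infty$. The conjugated maps still converge to $T$ uniformly in $C^1$.

Since $n_i,n_{i+1}\to\infty$ and $\eta\to0$, Lemma 4 shows that three quantities tend to zero: $\sup_{D'}|v|$, the slope of $D'$, and the $u$-coordinates at time $\min I_{i+1}$. Thus each $x\in D'_\infty$ lies on a strong unstable leaf of $\hat\Gamma_i$, and $T^gx\in\{u=0\}\subset U_{i+1}$, where $g=\min I_{i+1}-\max I_i$.

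Fix such an $x$. By (T), the $u$-space $\mathbb R^{k_i}$ has a subspace $Z$ of dimension $k_{i+1}$ such that $DT^g(x)Z$ is complementary to $\{u=0\}$. Along $\{u=0\}$ we have $\partial_zu'=0$. So for tangent vectors there, the slope recursion holds from any finite initial slope. Hence $DT^{g+r'}(x)Z$ has slope less than $1/2$ for some $r'$.

Take a small closed ball $\mathcal B$ around $x$. Slice $D'\cap\mathcal B$ according to the cosets of $Z$ in $u$-space. Since the slope of $D'$ tends to zero, the chords of a slice have directions converging to $Z$. By $C^1$ convergence, for late terms of the sequence the next $g+r'$ maps send each slice onto a $u$-set in $U_{i+1}$. They also multiply $u$-distances by at least a fixed positive constant.

By the induction hypothesis, the $k_{i+1}$-dimensional measure of each slice is at most the right side of (6). Fubini's theorem gives (6) for $D'\cap\mathcal B$. Finitely many such balls cover a neighbourhood of $D'_\infty$, so (6) follows. ∎

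**Corollary 7.** *Let $0<\kappa<\infty$. The points of the band $\{j\le\rho\le j+1\}$ whose orbits reach $\{\rho\ge L\}$ have volume at most $Ce^{-\kappa(L-j)}$. Among them, those whose itinerary up to the first hitting time has more than $m\ge1$ times outside $I_*$ have volume at most $Ce^{-c_0m}e^{-\kappa(L-j)}$. If $\kappa=\infty$, the first bound holds with exponent $2$.*

*Proof.* Points that start in $\{\rho\ge L\}$ satisfy the bounds trivially. For the others, (5) at the hitting time gives $h\sum f_in_i=L-j+O(1)$. The bound in Lemma 6 is therefore at most
$$Ce^{-\kappa(L-j)}\exp\Big(-h\sum_{i\ne*}(\lambda_i-\kappa f_i)n_i\Big).$$
By (H2) and (H3), $\lambda_i-\kappa f_i>0$ for $i\ne*$. Given $(n_i)_{i\ne*}$, there are boundedly many choices for $n_*$ and for the itinerary. Summing the geometric series gives both bounds.

If $\kappa=\infty$, the same sum converges because $\lambda_i-2f_i>0$ for all $i$. ∎

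## 3. Cutting the diffusion into runs

### 3.1 Steps

A *step* from $y=e^\rho\theta$ is the piece of $Y$ that starts at $y$ and has duration
$$\tau(y)=\int_0^h|\varphi_sy|^\beta ds=e^{\beta\rho}\tau(\theta).$$
Without noise it would end at $Ty$. Dividing space by $e^\rho$ and time by $\tau(y)$, the step solves
$$\xi(t)=\theta+\tau(\theta)\int_0^tb(\xi(s))\,ds+\tau(\theta)^{1/2}\,\mathsf w(t),\qquad 0\le t\le1, \tag{7}$$
with forcing $\mathsf w=e^{-\gamma\rho}w$. Here $w$ is a copy of $W|_{[0,1]}$ that is independent of the past.

For $\mathsf w$ in a small ball of $C([0,1];\mathbb R^d)$, the solution of (7) is unique and stays away from $0$. It depends smoothly on $(\theta,\mathsf w)$, with bounded derivatives up to order two. Denote its endpoint by $\Phi(\theta,\mathsf w)$.

Let $w_0,w_1,\dots$ be the i.i.d. noises of successive steps. Let $V_0,V_1,\dots$ be uniform on $[1,2]$ and independent of everything else. Fix a large constant $\bar\rho$ and a smooth cutoff $\chi$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put
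$$\Lambda_l=\max\Big(\bar\rho,\frac2\gamma\log\|w_l\|\Big),\qquad \Lambda_l'=\Lambda_l+V_l,$$
$$T_l(e^\rho\theta)=e^\rho\,\Phi\big(\theta,\chi(\rho-\Lambda_l)e^{-\gamma\rho}w_l\big).$$
For $\rho\ge\Lambda_l$ we have $e^{-\gamma\rho}\|w_l\|\le e^{-\gamma\rho/2}\le e^{-\gamma\bar\rho/4}e^{-\gamma\rho/4}$. So, for large $\bar\rho$, the sequence $(T_l)$ is admissible for every realization of the noise. Gaussian tails give
$$\mathbb P(\Lambda_l'>j)\le C\exp(-c_0e^{\gamma j}). \tag{8}$$
In particular, $\Lambda'_l=o(l)$ almost surely.

Call step $l$ *good* if it starts at a level above $\Lambda'_l$. A good step from $x$ ends at $T_lx$.

### 3.2 Blocks

A *block* started at $y\in\mathbb R^d$ consists of three consecutive pieces of $Y$:

1. A *free piece* of duration $1$, ending at a point $x_0$.
2. The *run* $r$, made of the successive good steps from $x_0$. It may be infinite, or empty (the zero path of duration $0$).
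3. If the run is finite, the first step that is not good, called the *terminal step*.

The next block starts where this one ends. By the strong Markov property, the starting points $y_0=0,y_1,\dots$ form a Markov chain. We write $\mathbb P_y$ for the law of a block started at $y$.

The run is a function of $x_0$ and the independent i.i.d. sequence $(w_l,V_l)$, which we extend beyond the terminal step by fresh copies. The orbit $x_{l+1}=T_lx_l$ is then defined for all $l$. It agrees with the diffusion up to the start of the terminal step.

A good step from level $\rho$ has height $\asymp e^\rho$ and duration $\asymp e^{\beta\rho}$. By the band count in Lemma 5, the duration of a run satisfies
$$\zeta(r)\asymp\|r\|^\beta. \tag{9}$$

We use the following heat kernel bound [16, Theorem 1.2], which applies because $|b(x)-b(y)|\le C(1+|x-y|)$. The time-one transition density of $Y$ is continuous and satisfies
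$$C^{-1}e^{-C|x-\Xi(y)|^2}\le p(y,x)\le Ce^{-|x-\Xi(y)|^2/C}.$$
Here $\Xi$ is the time-one map of a mollification of $b$, so $|\Xi(y)|\le C(1+|y|)$. The constants depend only on $d$, the covariance and the constant in the growth bound.

Thus the density $\psi_y$ of $x_0$ on $M$ is continuous and positive, and for every $q\ge1$,
$$\psi_y(\rho,\theta)\le C_q(1+|y|)^{q+d}\min(e^{\rho},e^{-q\rho}). \tag{10}$$

**Lemma 8.** *The height of the free piece has $q$-th moment at most $C_q(1+|y|)^q$. The height and duration of the terminal step, taken as $0$ if there is none, have all moments bounded uniformly in $y$.*

*Proof.* The first statement follows from Gronwall's inequality.

Let $\mathsf n$ be the index of the terminal step, so that $\rho_{\mathsf n}\le\Lambda'_{\mathsf n}$. By Gronwall's inequality in (7), its height is at most
$$C\big(e^{\rho_{\mathsf n}}+e^{(1-\gamma)\rho_{\mathsf n}}\|w_{\mathsf n}\|\big)\le Ce^{\Lambda'_{\mathsf n}}.$$
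Its duration obeys the same bound.

Put $Q(\rho)=\mathbb E[e^{q\Lambda_0'};\Lambda_0'\ge\rho]$. Since $\Lambda'_l$ is independent of the earlier steps,
$$\mathbb E_y\big[e^{q\Lambda'_{\mathsf n}};\mathsf n<\infty\big]=\mathbb E_y\sum_{l\le\mathsf n}Q(\rho_l)\le Q(0)+C\sum_{j\ge0}Q(j)<\infty.$$
We used the band count, (8), and the fact that only $l=\mathsf n$ can have $\rho_l<0$. ∎

**Lemma 9.** *Almost surely, an infinite run eventually stays in $U_i$ for an outgoing sink $\Gamma_i$.*

*Proof.* By Lemma 5, it eventually stays in some $U_i$. Its levels are positive, so $f_i>0$.

Suppose $k_i\ge1$, and fix the noises and a time $m$. By Lemma 4(b), the set of $x_m$ that stay in $U_i$ forever meets each slice $\{z=\text{const}\}$ in a null set. Hence it has volume zero. The $T_l$ are diffeomorphisms, and $x_0$ has a density and is independent of them. So this event has probability zero. ∎

## 4. Escape: proof of case I and Corollary 2

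Let $\Gamma_i$ be an outgoing sink. If $x_0\in U_i$, the orbit stays there and $\rho_l\ge\rho_0-C+lhf_i/2$. If also $\rho_0$ is large, (8) shows that all steps are good with probability at least $1/2$. So a block started in any fixed ball has an infinite run in $U_i$ with probability bounded below.

By Lemma 8, there is a fixed ball such that every block, with probability at least $1/2$, is infinite or ends in that ball. Hence almost surely some block is infinite. By Lemma 9, its run ends up near an outgoing sink. Each outgoing sink already has positive probability in the first block.

Along the infinite run, Lemma 4(a) gives $v_l\to0$ and convergence of $c_l-lh\omega$. Thus $\operatorname{dist}(x_l,T^lp)\to0$ for a random $p\in\hat\Gamma_i$, and
$$\tau(x_l)/\tau(T^lp)\to1.$$
Summing, the time at which $Y$ is at $x_l$ and the time at which $e_p$ is at $T^lp$ have ratio tending to $1$.

The forcing in (7) tends to $0$ along the run. Also $|e_p(t)|\asymp t^{1/\beta}$ and $|\dot e_p(t)|\le Ct^{1/\beta-1}$. Therefore
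$$|Y(t)-e_p(t)|=o(t^{1/\beta})\qquad\text{almost surely as }t\to\infty.$$
It follows that $S_\ell Y-S_\ell e_p\to0$ locally uniformly as $\ell\to0$. By (2), this proves case I. For an equilibrium $\theta_i$, the path $e_p(t)=(\beta f_it)^{1/\beta}\theta_i$ is fixed by every $S_\ell$.

This proof did not use (T). From (H1) it used only finitely many hyperbolic critical elements and the function $\Psi$. In Corollary 2 we have $f=(1+\alpha)\Theta$ and $G=\nabla\Theta$, so $\Psi=-\Theta$ works. The outgoing sinks are the positive local maxima of $\Theta$. ∎

## 5. The law of a large run

From now on $\kappa>0$. Every sink then has $f_i<0$, and by Lemma 9 all runs are finite.

A nonempty run starts at a positive level. Condition on the noises, apply Corollary 7, and sum over the bands using (10). For some $q$ and all $R>0$, this gives
$$\mathbb P_y(\|r\|>R)\le C(1+|y|)^qR^{-\kappa}, \tag{11}$$
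with exponent $2$ if $\kappa=\infty$.

For the rest of this section let $\kappa<\infty$. By (T), the stable manifolds of non-sinks meet a leaf $W^{uu}(p)$, $p\in\hat\Gamma_*$, in a null set. So $\mathfrak m_p$-almost every point of the leaf converges to a sink, and $\mathbf n_p$ is carried by loops.

The definition of $\mathfrak m_p$ gives
$$\mathbf n_{\sigma_ap}=S_{e^a}\mathbf n_p,\qquad \mathbf n_{\varphi_sp}=J_s(p)\,\mathbf n_p. \tag{12}$$
If $\varphi_sp=\sigma_{f_*s}p$, then $J_s(p)=e^{\lambda_*s}$. Hence
$$S_{e^a}\mathbf n_*=e^{\kappa a}\mathbf n_*. \tag{13}$$
This holds for all real $a$ if $\Gamma_*$ is an equilibrium, and for $a\in f_*P_*\mathbb Z$ if it is periodic.

Give paths of finite duration the metric
$$|\zeta-\zeta'|+\sup_t|r(t\wedge\zeta)-r'(t\wedge\zeta')|.$$
A *test function* is a bounded continuous $F\ge0$ that vanishes on $\{\|r\|\le H\}$ for some $H>0$. Put $R_n=e^{nhf_*}$, so that $R_n^\kappa=e^{nh\lambda_*}$.

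**Proposition 10.** *Let the starting point of a block have a law $\pi$ with all moments finite. There is a finite nonzero measure $\nu^\pi$ on $[0,f_*P_*]$ such that, for every test function $F$,*
$$R_n^\kappa\,\mathbb E_\pi F(S_{1/R_n}r)\longrightarrow\mathbf n^\pi(F),\qquad \mathbf n^\pi:=\int S_{e^a}\mathbf n_*\,\nu^\pi(da).$$
*Moreover, $0<\mathbf n_*(\|e\|>H)<\infty$ for all $H>0$.*

*Proof.* The density of $x_0$ is continuous and positive. By (10), it is at most $C_q\min(e^\rho,e^{-q\rho})$ for every $q$.

**Step 1: localization.** Let $\mathcal A_{m,K,n}$ be the event that $x_l\in U_*$ for $m\le l\le n-K$.

If $F(S_{1/R_n}r)\ne0$, the orbit reaches level $\log R_n-C$. Let $n_1$ be the first time it does so. By Corollary 7 and (10), outside an event of probability at most $Ce^{-c_0j}R_n^{-\kappa}$, we then have $0\le\rho_0\le j$, and all but $j$ of the times up to $n_1$ lie in $I_*$.

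In that case (5) gives $|n_1-n|\le Cj$. So $\mathcal A_{m,K,n}$ holds whenever $m,K\ge Cj$. Therefore
$$\lim_{m,K\to\infty}\limsup_{n\to\infty}R_n^\kappa\,\mathbb E_\pi\big[F(S_{1/R_n}r);\mathcal A_{m,K,n}^c\big]=0. \tag{14}$$

**Step 2: one unstable disc.** Fix $m$, $K$ and the sequence $(w_l,V_l)$, with $\Lambda'_l=o(l)$. In the coordinates of $U_*$, the point $x_m$ has a positive continuous density $\psi^{(m)}\le C_me^{-|\rho|}$. Here $C_m$ is deterministic, and $c^2$, if present, ranges over one period.

Fix $z$, and put
$$\mathcal G_m=\{z\}\times\{|u|\le\delta\},\qquad\mathcal G_{l+1}=T_l\mathcal G_l\cap U_*.$$
By Lemma 4, these are graphs over the whole ball. Exactly one point $x_m^*\in\mathcal G_m$ stays in $U_*$ forever: it exists by compactness and is unique by expansion. Let $(x_l^*)_{l\ge0}$ be its orbit.

The levels of $\mathcal G_l$ grow linearly, so $\eta_l$ decays exponentially. By Lemma 4, so do $\sup_{\mathcal G_l}|v|$, the slope of $\mathcal G_l$, and $|u_l^*|$. Hence $c_l^*-lh\omega$ converges to some $c_\infty$. The graph $\mathcal G_l$, translated by $-lh\omega$, converges in $C^1$ to the local unstable leaf of $p=(c_\infty,0,0)$. By our choice of $h$, translation by $h\omega$ acts on $M$ as the shift $\sigma_{hf_*}$.

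Parametrize the points of $\mathcal G_m$ that satisfy $\mathcal A_{m,K,n}$ by $\xi=u_{n-K}$, where $|\xi|\le\delta$. Fix $\xi$ and let $n\to\infty$. By expansion, $x_l\to x_l^*$ for each fixed $l$. Also
$$\sigma_{-\log R_n}x_{n-K}\longrightarrow x(\xi):=(c_\infty-Kh\omega,0,\xi)\in W^{uu}_{\rm loc}(T^{-K}p). \tag{15}$$

Let $\mathsf J_l$ be the Jacobian of $u_l\mapsto u_{l+1}$ along $\mathcal G_l$. By (3), for some $\vartheta_1<1$,
$$|\log\mathsf J_l(x_l)-h\lambda_*|\le C(|u_l|+|v_l|+\eta_l)\le C_{z,m}\big(\vartheta_1^{\,l}+\vartheta_1^{\,n-K-l}\big).$$
For fixed $l$, $\mathsf J_l(x_l)\to\mathsf J_l(x_l^*)$. For fixed $i=n-K-l$, $\mathsf J_l(x_l)\to\mathsf J(T^{-i}x(\xi))$, where $\mathsf J=|\det\partial_uu'|$ is the corresponding Jacobian of $T$. Dominated convergence at both ends of the product gives
$$R_n^\kappa\Big|\det\frac{\partial u_m}{\partial\xi}\Big|\longrightarrow \Pi\,e^{Kh\lambda_*}\varrho(x(\xi)), \tag{16}$$
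where
$$\Pi=e^{mh\lambda_*}\prod_{l\ge m}\frac{e^{h\lambda_*}}{\mathsf J_l(x_l^*)}\in(0,\infty),\qquad\varrho(x)=\prod_{i\ge1}\frac{e^{h\lambda_*}}{\mathsf J(T^{-i}x)}.$$
Since $\sum E_l\le C$, the left side of (16) is bounded by a deterministic constant $C_{m,K}$.

On a local leaf, $\varrho\,du$ is a constant multiple of its measure $\mathfrak m$. Also $\varrho(Tx)\mathsf J(x)=e^{h\lambda_*}\varrho(x)$. So $T^K$ carries $e^{Kh\lambda_*}\varrho(x(\xi))\,d\xi$ to a multiple of $\mathfrak m_p$ restricted to
$$\mathcal W_K(p)=T^KW^{uu}_{\rm loc}(T^{-K}p),$$
and the multiple does not depend on $K$. The sets $\mathcal W_K(p)$ increase to $W^{uu}(p)$.

**Step 3: convergence of the run.** The orbit $x^*$ does not depend on $(V_l)$. So almost surely $\rho(x_l^*)\ne\Lambda_l'$ for all $l$.

If $\rho(x_l^*)<\Lambda'_l$ for some $l$, then for large $n$ the run stops by step $l$. Its height stays bounded, so $F(S_{1/R_n}r)=0$.

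Otherwise we say that $x^*$ *survives*. In that case, for every fixed $i$ and all large $n$, all steps up to $n-K+i$ are good. For bounded $l$ this follows from $x_l\to x_l^*$. For the other $l$ it follows from the linear growth of the levels and $\Lambda'_l=o(l)$.

Assume that $x^*$ survives, and that $x(\xi)$ lies in the basin of a sink $\Gamma_j$, which holds for almost every $\xi$. Split $S_{1/R_n}r$ into three parts.

* By (15) and (7), the part between steps $n-K-i$ and $n-K+i$ converges to the corresponding part of $e_{x(\xi)}$.
* By Lemma 4(a), the height and duration of the earlier part tend to zero when $n\to\infty$ and then $i\to\infty$.
* The same is true of the later part. Indeed, for large $i$ the point $T^ix(\xi)$ lies in the interior of $U_j$, at a level tending to $-\infty$. Every orbit in $U_j$ stays there, with $c^1$ decreasing linearly.

Hence $S_{1/R_n}r\to e_{x(\xi)}$.

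**Step 4: integration.** By dominated convergence in $\xi$, $z$ and $(w_l,V_l)$,
$$\lim_nR_n^\kappa\,\mathbb E_\pi\big[F(S_{1/R_n}r);\mathcal A_{m,K,n}\big]=\int_{\hat\Gamma_*}\mu_m(dp)\int_{\mathcal W_K(p)}F(e_x)\,\mathfrak m_p(dx). \tag{17}$$
Up to the normalization of $\mathfrak m_p$, the measure $\mu_m$ is the image under $p$ of
$$\Pi\,\psi^{(m)}(x_m^*)\,\mathbf 1_{\{x^*\text{ survives}\}}\,dz\,d\mathbb P.$$
It depends on neither $K$ nor $F$. Moreover $\mu_0\neq0$, because (8) shows that $x^*$ survives with positive probability when $z$ has a high level.

Every $p\in\hat\Gamma_*$ equals $\varphi_s\sigma_ap_*$ for some $s$ and some $a\in[0,f_*P_*]$. By (12), as $K\to\infty$ the right side of (17) increases to
$$I_m(F)=\int (S_{e^a}\mathbf n_*)(F)\,\nu_m(da),$$
for a measure $\nu_m$ on $[0,f_*P_*]$, with $\nu_0\ne0$. The numbers $I_m(F)$ increase with $m$ and are bounded by (11). By (14), their limit equals $\lim_nR_n^\kappa\mathbb E_\pi F(S_{1/R_n}r)$.

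Since $I_0(F)<\infty$ for all test functions, $\mathbf n_*(\|e\|>H)<\infty$. This mass is positive, because points of the leaf near $p_*$ give arbitrarily high loops. Taking $F\ge\mathbf 1_{\{\|r\|\ge1\}}$ now shows that the masses of the $\nu_m$ are bounded.

Let $\nu^\pi$ be a weak limit point of $(\nu_m)$. The function $a\mapsto(S_{e^a}\mathbf n_*)(F)$ is continuous by dominated convergence. So $\lim_mI_m(F)=\mathbf n^\pi(F)$. Finally, $\nu^\pi\ne0$ because $I_m\ge I_0$. ∎

## 6. Freezing and cascades

By Lemma 8, $\sup_y\mathbb E_y|y_1|^q<\infty$ for all $q$. In particular, from any starting point $y_1$ lies in a fixed ball with probability at least $1/2$. For $y$ in that ball, the densities $p(y,\cdot)$ have a common positive lower bound on the unit ball.

So the chain $(y_k)$ satisfies Doeblin's condition in two steps. It has a unique invariant law $\pi$, which has all moments. The sequence of blocks obeys the ergodic theorem from any starting point.

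Let $r_k$ be the run in block $k$. By (11) and Lemma 8,
$$\sup_k\mathbb P(\|r_k\|>R)\le CR^{-\kappa}, \tag{18}$$
again with exponent $2$ if $\kappa=\infty$. The heights and durations of the free pieces and terminal steps have all moments, uniformly in $k$. In particular, among the first $O(R^\beta)$ blocks their largest height is $o(R)$ in probability.

### 6.1 Proof of case III

Fix $t_0,H>0$.

Suppose $\kappa>\beta$. Every block lasts at least time $1$, so at most $t_0R^\beta+1$ blocks start by time $t_0R^\beta$. By (18), the probability that one of their runs exceeds height $HR$ tends to zero.

Suppose $\kappa=\beta$. Proposition 10 gives $\mathbb P_\pi(\|r\|>R)\ge c_0R^{-\beta}$ for large $R$. Hence $\mathbb E_\pi\zeta(r)=\infty$ by (9). By the ergodic theorem, for any $s>0$ the first $\lfloor sR^\beta\rfloor$ blocks last longer than $t_0R^\beta$ with probability tending to $1$. By (18), the probability that one of their runs exceeds height $HR$ is at most $CsH^{-\beta}$. Let $s\to0$.

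In both cases $\sup_{t\le t_0}|S_{1/R}Y(t)|\to0$ in probability. ∎

### 6.2 Proof of case II

**The limit process.** Put $\mathbf n=\mathbf n^\pi$. By (13) and Proposition 10, $\mathbf n(\|e\|>H)\asymp H^{-\kappa}$ for all $H>0$. Hence
$$\mathbf n(\zeta>t)\asymp t^{-\kappa/\beta}.$$
Since $0<\kappa/\beta<1$, the cascade $X$ with loop measure $\mathbf n$ is well defined and continuous. It solves the integral equation, because $b(0)=0$ and $b$ integrates to zero over each loop.

The zero set of $X$ is the closed range of the driftless subordinator $\Sigma(s)=\sum_{s_j\le s}\zeta(e_j)$. The Laplace exponent of $\Sigma$ at $q$ is comparable to $q^{\kappa/\beta}$. So the zero set accumulates at $0$ and has Hausdorff dimension $\kappa/\beta$ [17, Chapter 5].

**Poisson convergence.** Write $R=R_n$. We claim that the points $(k/R^\kappa,S_{1/R}r_k)$, away from paths of small height, converge to the Poisson process of intensity $ds\otimes\mathbf n$. We use the compensator method of Durrett and Resnick [18].

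For a test function $F$, put $F_n(y)=R^\kappa\mathbb E_yF(S_{1/R}r)$. By Proposition 10 and (11), $F_n$ converges pointwise to some $F_\infty$, and $F_n\le C(1+|y|)^q$. By dominated convergence, $\pi(F_\infty)=\mathbf n(F)$.

Apply the ergodic theorem to $F_\infty$ and to $\sup_{n\ge n_0}|F_n-F_\infty|$, and then let $n_0\to\infty$. This gives
$$\sum_{k\le sR^\kappa}R^{-\kappa}F_n(y_k)\to s\,\mathbf n(F)\qquad\text{almost surely}. \tag{19}$$
By the moment bounds, the largest term of the sum tends to zero in probability.

Now let $g(s,r)$ be a compactly supported step function of $s$ whose values are test functions of $r$. Put
$$g_k=g(k/R^\kappa,S_{1/R}r_k),\qquad a_k=\mathbb E\big[1-e^{-g_k}\mid\text{earlier blocks}\big].$$
By (19), $\sum a_k\to\bar a:=\iint(1-e^{-g})\,ds\,d\mathbf n$ and $\max a_k\to0$ in probability.

The partial products of $e^{-g_k}/(1-a_k)$ form a martingale of mean one. Stop it just before $\sum a_k$ exceeds $\bar a+1$ or some $a_k$ exceeds $1/2$. The stopped martingale is uniformly bounded, and the stopping occurs with vanishing probability. Hence $\mathbb Ee^{-\sum g_k}\to e^{-\bar a}$. This convergence of Laplace functionals proves the claim.

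**Convergence of paths.** Fix $t_0$. Choose $s_0$ so that $\Sigma(s_0)>t_0+2$ with probability close to one. Take $H>0$ with $\mathbf n(\|e\|=H)=0$. Let $X^H$ be the concatenation of the finitely many loops with $s_j\le s_0$ and $\|e_j\|>H$.

By the claim and Skorokhod's representation, we may assume that the rescaled runs of height above $H$ among the first $s_0R^\kappa$ blocks converge, in order, to these loops.

With probability tending to one, all other pieces of these blocks have rescaled height at most $H$. Let $\Delta$ be their total rescaled duration. By (9), (18) and Lemma 8,
$$\mathbb E\Delta\le Cs_0R^{\kappa-\beta}\Big(1+\int_0^{HR}x^{\beta-1-\kappa}dx\Big)\le Cs_0\big(R^{\kappa-\beta}+H^{\beta-\kappa}\big).$$

All solutions of the ODE from $0$ are Lipschitz on $[0,t_0+1]$, with a common constant. So if $\Delta<1$ and $X^H$ lasts longer than $t_0+1$, then
$$\sup_{t\le t_0}|S_{1/R}Y(t)-X^H(t)|\le H+C\Delta+o(1).$$
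The same estimate compares $X$ with $X^H$. The omitted loops of $X$ have expected total duration at most $Cs_0H^{\beta-\kappa}$. Letting $n\to\infty$, then $H\to0$, then $s_0\to\infty$, we obtain
$$S_{1/R_n}Y\Rightarrow X.$$

Finally, write any small $\ell$ as $e^a/R_n$ with $a\in[0,hf_*]$. Since $a$ ranges over a compact set, the distance between the laws of $S_\ell Y$ and $S_{e^a}X$ tends to zero. By (13), $S_{1/R_n}X$ has the law of $X$, so $S_{e^a}X$ has the law of $S_\ell X$.

If $\Gamma_*$ is an equilibrium, then $\mathbf n$ is a multiple of $\mathbf n_*$, and (13) holds for all $a$. So $X$ is self-similar. Together with (2), this completes the proof of Theorem 1. ∎

## 7. Proof of Proposition 3

Let $g=1+\mu-\cos\theta$ with $0<\mu\le1$. The whole circle is an outgoing periodic sink. Its period $P=\oint d\theta/g$ tends to infinity as $\mu\to0$.

The spirals $e_p$ are labelled by the flow-invariant phase
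$$\Omega=\rho-\int_\pi^\theta\frac{d\theta'}{g(\theta')}\pmod P,$$
and $S_\ell$ adds $\log\ell$ to the phase. By case I, $X^\varepsilon$ can converge only if the phase of $X$ is uniform on $\mathbb R/P\mathbb Z$. We show that it is not uniform. All constants below are independent of $\mu$, and $h=1$.

Fix a large $L$. Follow $Y$ through the first free piece and then through successive steps, with starting points $x_l=(\rho_l,\theta_l)$. With probability at least $c_0>0$,
$$L\le\rho_0\le L+1,\qquad|\theta_0-\pi|\le1,\qquad \|w_l\|\le e^{\gamma(L+l/2)/2}\quad\text{for all }l.$$
On this event, induction using (7) gives $\rho_l\ge L+l/2$ and
$$\operatorname{dist}(x_{l+1},Tx_l)\le\eta_l:=Ce^{-\gamma(L+l/2)/2}.$$

We have $|g'|\le\sqrt{2g}$. So $g^{-1/2}$ changes by at most $1$ under $T$, and $\sqrt g$ is $1$-Lipschitz. Choose $L$ so large that $\eta_l\le\frac1{(2l+3)(2l+4)}$ for all $l$. Induction then gives $g(\theta_l)^{-1/2}\le2l+2$, and $g^{-1/2}\le2l+4$ on the segment from $Tx_l$ to $x_{l+1}$.

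The phase therefore changes by at most $C(l+1)^2\eta_l$ in step $l$. This is summable, and by Section 4 the limiting phase is that of $X$. So, with probability at least $c_0$, the phase of $X$ lies in a fixed arc of length $C$. Once $P>C/c_0$, it is not uniform. ∎

## References

1. R. Bafico, P. Baldi, *Small random perturbations of Peano phenomena*, Stochastics 6 (1982), 279–292.
2. U. S. Fjordholm, M. Musch, A. Pilipenko, *The zero-noise limit of SDEs with $L^\infty$ drift*, arXiv:2205.15082.
3. R. Buckdahn, Y. Ouknine, M. Quincampoix, *On limiting values of stochastic differential equations with small noise intensity tending to zero*, Bull. Sci. Math. 133 (2009).
4. L. Galeati, F. Giovagnini, M. Sorella, *Non-selection of Lagrangian trajectories in the zero-noise limit for a class of stochastic regularizations*, arXiv:2606.07096.
5. A. Kulik, A. Pilipenko, *On regularization by a small noise of multidimensional ODEs with non-Lipschitz coefficients*, arXiv:2007.10911.
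6. A. Pilipenko, F. N. Proske, *Small noise perturbations in multidimensional case*, arXiv:2106.09935.
7. F. Delarue, M. Maurelli, *Zero noise limit for multidimensional SDEs driven by a pointy gradient*, arXiv:1909.08702.
8. C. Li, L. Zhang, *Selection in the zero-noise limit for high-dimensional diffusions with measurable drift*, arXiv:1202.4131 (revised version).
9. T. D. Drivas, A. A. Mailybaev, *'Life after death' in ordinary differential equations with a non-Lipschitz singularity*, Nonlinearity 34 (2021).
10. T. D. Drivas, A. A. Mailybaev, A. Raibekas, *Statistical determinism in non-Lipschitz dynamical systems*, Ergodic Theory Dynam. Systems 44 (2024), 1856–1884.
11. J. Palis, W. de Melo, *Geometric Theory of Dynamical Systems*, Springer, 1982.
12. R. Bowen, D. Ruelle, *The ergodic theory of Axiom A flows*, Invent. Math. 29 (1975), 181–202.
13. D. P. Herzog, J. C. Mattingly, *Noise-induced stabilization of planar flows I*, arXiv:1404.0957.
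14. Y. Bakhtin, Z. Pajor-Gyulai, *Tails of exit times from unstable equilibria on the line*, arXiv:1810.05341.
15. K. R. Meyer, *Energy functions for Morse Smale systems*, Amer. J. Math. 90 (1968), 1031–1040.
16. S. Menozzi, A. Pesce, X. Zhang, *Density and gradient estimates for non degenerate Brownian SDEs with unbounded measurable drift*, J. Differential Equations 272 (2021); arXiv:2006.07158.
17. J. Bertoin, *Subordinators: examples and applications*, Lecture Notes in Math. 1717, Springer, 1999.
18. R. Durrett, S. I. Resnick, *Functional limit theorems for dependent variables*, Ann. Probab. 6 (1978), 829–846.
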